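# Sharp level repulsion for symmetric random matrices with discrete entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of a symmetric random matrix with independent subgaussian entries. The entries may be discrete and need not be identically distributed. We prove that, for all $i$, $k$ and $\varepsilon$,
$$\mathbb P\big(\lambda_{i+k}-\lambda_i\le \varepsilon k/\sqrt n\big)\le (C\varepsilon)^{k(k+3)/2}+2e^{-cn}.$$
The exponent and the scale are both optimal. In particular, consecutive eigenvalues repel quadratically, and the smallest gap is at least of order $1/n$.

## 1. Introduction

Fix $K\ge1$. Let $\mathcal M_n(K)$ be the class of real symmetric $n\times n$ random matrices
$$A=W+F+\mu\mathbf 1\mathbf 1^T$$
with the following properties.

- The entries $W_{ij}$, $i\le j$, are independent and centred, with $\|W_{ij}\|_{\psi_2}\le K$.
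- $\mathbb EW_{ij}^2\ge 1/K$ for $i\ne j$.
- $F$ and $\mu$ are deterministic, with $\|F\|\le K\sqrt n$ and $|\mu|\le K$.

This class contains symmetric sign matrices, the inhomogeneous matrices of Song and Wang [SW], and the adjacency matrix of $G(n,p)$ for fixed $p\in(0,1)$.

### Previous results

Without smoothness assumptions, the best bounds we know for $\mathbb P(\lambda_{i+k}-\lambda_i\le\delta/\sqrt n)$ are as follows.

| Source | Bound | Setting |
|---|---|---|
| Nguyen, Tao, Vu [NTV] | $O(\delta^{c_k})$, with $c_1=1$, $c_2=3$, $c_k\ge (k^2+2k)/3$ | i.i.d., $k$ fixed, $\delta\ge n^{-O(1)}$ |
| Campos, Jenssen, Michelen, Sahasrabudhe [CJMS2] | $(C\delta)^k+2e^{-cn}$ | i.i.d., $k\le cn$ |
| Song, Wang [SW, Theorem 1.1] | $(C\delta)^{k(k+1)/2}+e^{-cn}$ | inhomogeneous, $k\le cn/\log n$ |
| This paper | $(C\delta/k)^{k(k+3)/2}+2e^{-cn}$ | $\mathcal M_n(K)$, all $k$ |

Nguyen [N] and [SW, Theorem 1.3] obtain the factor $1/k$ for large $k$, with non-optimal exponents. For $k=1$, the earlier bounds in the table are linear in $\delta$. They give a smallest gap of at least $n^{-3/2-o(1)}$.

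Optimal repulsion exponents were known for smooth entries [ESY, BEYY]. The smallest gap has order $1/n$ for the Gaussian Orthogonal Ensemble (GOE) [FTW], and Bourgade [B] proved universality of the smallest bulk gaps for smooth entries.

For entries supported on sufficiently many points, Zhang [Z] proved bulk gap universality with error $n^{-1/2+\tau}$. This detects quadratic repulsion only for $\delta$ above roughly $n^{-1/4}$. He also proved universality of the smallest bulk gap for such complex matrices, and left the real case as a conjecture.

### New results

The constants $C,c>0$ below depend only on $K$.

**Theorem 1.1.** Let $A\in\mathcal M_n(K)$. For all $1\le k<n$, $1\le i\le n-k$ and $\varepsilon\ge0$,
$$\mathbb P\big(\lambda_{i+k}-\lambda_i\le \varepsilon k/\sqrt n\big)\le (C\varepsilon)^{k(k+3)/2}+2e^{-cn}.$$

**Theorem 1.2.** Let $A\in\mathcal M_n(K)$. For all $|E|\le K\sqrt n$, $1\le k\le n$ and $\varepsilon\ge 0$,
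$$\mathbb P\big(\#\{j:|\lambda_j-E|\le \varepsilon k/\sqrt n\}\ge k\big)\le (C\varepsilon)^{k(k+1)/2}+2e^{-cn}.$$

The case $k=1$, $E=0$ extends the least singular value theorem of [CJMS2] from i.i.d. entries to $\mathcal M_n(K)$. Theorem 1.1 with $k=1$ and a union bound give the following.

**Corollary 1.3.** For $A\in\mathcal M_n(K)$ and $\varepsilon\ge0$,
$$\mathbb P\big(\min_i(\lambda_{i+1}-\lambda_i)\le\varepsilon/n\big)\le C\varepsilon^2+2e^{-cn}.$$

The main term of Theorem 1.1 is optimal, uniformly in $k$ and $n$.

**Proposition 1.4.** For the GOE and every $1\le k<n$, at least half of the indices $i\le n-k$ satisfy
$$\mathbb P(\lambda_{i+k}-\lambda_i\le\varepsilon k/\sqrt n)\ge(c\varepsilon)^{k(k+3)/2}\qquad(0\le\varepsilon\le1).$$

For fixed $k$ an exponential additive term is also necessary. Indeed, the first $k+2$ rows of a sign matrix coincide with probability at least $2^{-(k+2)n}$.

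For growing $k$ we do not obtain the natural additive term $e^{-ckn}$. That term is known for the corank [LYY]. It is also known at $E=0$, with a non-optimal exponent of $\varepsilon$ and a restricted range of $k$ [SW, Theorem 1.5].

### Method

As in [ESY, NTV, SW], we delete one row and column at a time. A cluster of $j$ eigenvalues imposes $j-1$ linear conditions and one quadratic condition on the deleted column. The linear conditions alone give the exponent of [SW].

Our main new ingredient, Proposition 4.1, gains a full factor $\varepsilon$ from each of the $j$ conditions. It needs no local information about the other eigenvalues of the minor. Its first step is decoupling [CTV] with the linear conditions retained, in the spirit of [KS]. Its second step is an analytic continuation argument for quadratic forms of nearly low rank, where decoupling is insufficient. A related Gaussian estimate appears in [APSSS].

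The arithmetic input is Proposition 3.1, an inhomogeneous analogue of the quasi-randomness theorem of [CJMS2]. We prove it by a short first-moment volume computation. The proof uses compressible vectors and least common denominators [RV1], and averaging over vectors [T, LTV]. It also uses the zeroed-out matrix, rank splitting and negative correlation ideas of [CJMS1].

### Conventions

Constants $C,c$ may change from line to line. We assume that $n$ is large, which the factor $2$ in the theorems permits. We write $|x|$ for the Euclidean norm and $w_J$ for the restriction of $w$ to $J$, extended by zero when needed. The letter $g$ denotes an independent standard Gaussian vector of the appropriate dimension. Thus $e^{-|x|^2/2}=\mathbb Ee^{\mathrm i\langle g,x\rangle}$.

Besides Cauchy interlacing, we use two standard results about independent centred variables with bounded subgaussian norms.

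- **Norm bounds** [V, §4.4]. We have $\mathbb P(\|W\|>C\sqrt n)\le e^{-n}$. A $d\times l$ matrix with such entries and $l\le d$ has expected norm at most $C\sqrt d$.
- **Hanson–Wright** [RV2]. For a real matrix $M$,
$$\mathbb P(|X^TMX-\mathbb EX^TMX|>s)\le2\exp\big(-c\min(s^2/\|M\|_{HS}^2,\ s/\|M\|)\big).$$

## 2. Characteristic functions

Call a random vector $X$ *admissible* if its coordinates are independent and centred, with variances at least $c$ and subgaussian norms at most $C$. Let $X'$ be an independent copy of $X$, and let $\phi_j$ be the characteristic function of $X_j$. Put
$$\delta_j(s)=1-|\phi_j(s)|^2=\tfrac12\mathbb E\big|1-e^{\mathrm is(X_j-X_j')}\big|^2,\qquad \Delta_X(w)=\sum_j\delta_j(w_j),\qquad \psi_X=e^{-\Delta_X/4}.$$
We often omit the subscript $X$. Clearly $|\mathbb Ee^{\mathrm i\langle w,X\rangle}|\le\psi(w)$. The triangle inequality in $L^2$ and Taylor's theorem give
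$$\sqrt{\Delta(w+w')}\le\sqrt{\Delta(w)}+\sqrt{\Delta(w')},\qquad \Delta(w)\le C|w|^2,\qquad \delta_j(s)\ge cs^2\quad(|s|\le c).\tag{2.1}$$

The function $\psi$ is the characteristic function of a compound Poisson vector $\xi$. Hence, for every real matrix $\Lambda$,
$$\mathbb E\psi(w+\Lambda g)=\mathbb Ee^{\mathrm i\langle w,\xi\rangle-|\Lambda^T\xi|^2/2}\le\mathbb E\psi(\Lambda g).\tag{2.2}$$

Suppose $s_0$ minimises $\delta_j$ on an interval of length $c$. By (2.1), $\delta_j(s)\ge\delta_j(s-s_0)/4\ge c(s-s_0)^2$ on that interval. Summing over intervals gives
$$\int_{\mathbb R}e^{-s^2/(2R^2)-\delta_j(s)/\gamma^2}\,ds\le C\gamma(1+R)\qquad(\gamma,R>0).\tag{2.3}$$

The next lemma shows that a small quadratic perturbation preserves the decay of the characteristic function.

**Lemma 2.1.** There is $\theta\in(0,1)$ such that the following holds. Let $X$ be admissible, $w$ a real vector, $\ell$ a complex vector, and $M$ a complex matrix with $\|M\|\le\theta$. Then
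$$\big|\mathbb Ee^{\mathrm i\langle w,X\rangle+\ell^TX+X^TMX}\big|\le C\psi(w)\exp\big(\operatorname{Re}\mathbb EX^TMX+C|\ell|^2+C\|M\|_{HS}^2\big).\tag{2.4}$$
In particular, for all sufficiently small $\beta>0$ and all real symmetric matrices $0\le R\le 1$,
$$\big|\mathbb Ee^{\mathrm i\langle w,X\rangle-\beta X^TRX}\big|\le C\psi(w)e^{-c\beta\operatorname{tr}R}.\tag{2.5}$$

*Proof.* Let $f=\ell^TX+X^TMX-\mathbb EX^TMX$. Use the orthogonal Hoeffding decomposition
$$e^{\mathrm i\langle w,X\rangle}=\sum_Sh_S,\qquad h_S=\prod_{j\in S}\big(e^{\mathrm iw_jX_j}-\phi_j(w_j)\big)\prod_{j\notin S}\phi_j(w_j).$$
Each monomial of $f^l$ involves at most $2l$ coordinates. So $\mathbb Eh_Sf^l=0$ when $|S|>2l$. Moreover,
$$\sum_{|S|\le2l}\mathbb E|h_S|^2\le4^l\sum_S2^{-|S|}\mathbb E|h_S|^2=4^l\prod_j\big(1-\tfrac12\delta_j(w_j)\big)\le4^l\psi(w)^2.$$
Therefore $|\mathbb Ee^{\mathrm i\langle w,X\rangle}f^l|\le2^l\psi(w)\|f^l\|_{L^2}$. Since $|f|^l/l!\le4^{-l}e^{4|f|}$, summing the exponential series gives
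$$|\mathbb Ee^{\mathrm i\langle w,X\rangle+f}|\le2\psi(w)\big(\mathbb Ee^{8|f|}\big)^{1/2}.$$

Apply Hölder's inequality to the real and imaginary parts of the linear and quadratic terms of $f$. Integrating the subgaussian and Hanson–Wright tail bounds then gives
$$\mathbb Ee^{8|f|}\le C\exp(C|\ell|^2+C\|M\|_{HS}^2),$$
provided $\theta$ is small. This proves (2.4).

For (2.5), use $\mathbb EX^TRX\ge c\operatorname{tr}R$ and $\|R\|_{HS}^2\le\operatorname{tr}R$. ∎

## 3. Approximate eigenvectors have no arithmetic structure

**Proposition 3.1.** Let $B\in\mathcal M_n(K)$, let $X\in\mathbb R^n$ be admissible, let $y\in\mathbb R^n$ be deterministic, and let $L$ be a constant. With probability at least $1-e^{-cn}$,
$$\Delta_X(w_J)+\frac1n\operatorname{dist}\big((B-E)w,\mathbb Ry\big)^2\ge c\min(|w|^2,n)\tag{3.1}$$
holds for all $|E|\le L\sqrt n$, all $J\subset[n]$ with $|J|\ge n/3$, and all $|w|\le e^{cn}$. The constant $c$ does not depend on $y$.

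*Proof.* Put $B_0=W+F$ and $U=\operatorname{span}(y,\mathbf 1)$. We show that, for a small constant $\gamma$, it is exponentially unlikely that some triple $(E,J,w)$ with $E,J$ as above satisfies
$$\sqrt n\le|w|\le e^{\gamma^3n},\qquad\operatorname{dist}((B_0-E)w,U)\le\gamma n,\qquad\Delta_X(w_J)\le\gamma^2n.\tag{3.2}$$
This gives (3.1) for $|w|\ge\sqrt n$. For $0<|w|<\sqrt n$, apply that case to $lw$ with $l=\lceil\sqrt n/|w|\rceil$, and use $\Delta(lw_J)\le l^2\Delta(w_J)$.

All constants in the rest of the proof are independent of $\gamma$, which is chosen last.

**Step 1: spread coordinates.** We claim that, for some constant $a>0$, the following event $\mathcal G$ has probability at least $1-e^{-cn}$:

> $\|B_0\|\le C\sqrt n$, and every unit vector $v$ with $\operatorname{dist}((B_0-E)v,U)\le a\sqrt n$ for some $|E|\le L\sqrt n$ has at least $an$ coordinates with $a\le\sqrt n|v_j|\le1/a$.

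Call such coordinates *spread*.

Fix a unit vector $v$ and a vector $z$. One of the two halves $I$ of $[n]$ has $|v_I|^2\ge1/2$. The sums $\zeta_i=\sum_{j\in I}W_{ij}v_j$, $i\notin I$, form an admissible vector. By (2.1),
$$\sup_s\mathbb Ee^{-(\zeta_i-s)^2/2}\le\mathbb E\psi_{\zeta_i}(g)\le1-c.$$
Conditioning on the other entries of $W$ gives $\mathbb P(|Wv-z|\le c\sqrt n)\le e^{-cn}$.

Take a union bound over an $a_1$-net of the unit vectors with at most $a_2n$ nonzero coordinates. Include also $a_1\sqrt n$-nets for $E$ and for the ball of radius $C\sqrt n$ in $U$. The first net has size at most $\binom n{\lfloor a_2n\rfloor}(3/a_1)^{a_2n}$, and the others have bounded size. Choose $a_1$ small and then $a_2$ small.

Outside an exponentially unlikely event, every unit $v$ with $\operatorname{dist}((B_0-E)v,U)\le a_1\sqrt n$ is then at distance more than $a_1$ from all vectors with at most $a_2n$ nonzero coordinates. Its coordinates of modulus at most $(a_2n)^{-1/2}$ thus have squared sum at least $a_1^2$. At least $a_1^2a_2n/2$ of them must have modulus at least $a_1/\sqrt{2n}$. This proves the claim.

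**Step 2: comparison with a rectangular matrix.** Let $W'$ be an independent copy of $W$. For $i\ne j$ put
$$\widetilde W_{ij}=b_{ij}(W_{ij}-W_{ij}')\mathbf 1_{\{|W_{ij}-W'_{ij}|\le C\}},$$
where the $b_{ij}$ are independent Bernoulli$(1/2)$ variables. For large $C$, these variables are symmetric and bounded, with variance at least $c$. If $\phi_{ij}$ is the characteristic function of $W_{ij}$, then that of $\widetilde W_{ij}$ is at least $(1+|\phi_{ij}|^2)/2\ge|\phi_{ij}|$.

For $I\subset[n]$ let $H=(\widetilde W_{ij})_{i\notin I,\,j\in I}$, with rows $H_i$. For all $x,z\in\mathbb R^n$,
$$\mathbb Ee^{-|Wx-z|^2/(2n)}\le\mathbb E\prod_{i\notin I,\,j\in I}\Big|\phi_{ij}\Big(\frac{g_ix_j+g_jx_i}{\sqrt n}\Big)\Big|\le\mathbb Ee^{-(|Hx_I|^2+|H^Tx_{I^c}|^2)/(2n)}.\tag{3.3}$$

**Step 3: a determinant estimate.** Let $|I|=d=2\lfloor\rho n\rfloor$, where $\rho\le\min(a,1/4)$ is a sufficiently small constant. We claim that, for $u\in\mathbb R^I$ and $1\le N\le e^{cn}$,
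$$\mathbb E\Big[e^{-|Hu|^2/(2n)}\det\Big(1+\frac{N^2}nH^TH\Big)^{-1/2}\Big]\le C^nN^{-d}\,\Pi(u),\tag{3.4}$$
where
$$\Pi(u)=\prod_{i\notin I}\mathbb E\psi_{H_i}(gu/\sqrt n)$$
and $g$ is a scalar Gaussian.

For $1\le l\le d$, let $\mathcal V_l$ be the set of $d\times l$ matrices with all singular values in $[1/2,2]$. It lies in a Hilbert–Schmidt ball of radius $2\sqrt l$, so its volume is at most $(C/\sqrt d)^{dl}$. For $V\in\mathcal V_l$, apply (2.5) to each row of $H$, with $R=VV^T/4$, $w=gu/\sqrt n$ and a fixed small $\beta$. Averaging over $g$ gives
$$\mathbb Ee^{-|Hu|^2/(2n)-\beta\|HV\|_{HS}^2/4}\le C^ne^{-cnl}\,\Pi(u).\tag{3.5}$$

Let $\kappa$ be the number of singular values of $H$ that are at most $\tau\sqrt n$, where $\tau$ is a small constant. Suppose $\kappa\ge l$. Then some $d\times l$ matrix $V_0$ with orthonormal columns satisfies $\|HV_0\|_{HS}^2\le\tau^2nl$.

Let $\Xi$ be a $d\times l$ matrix with independent entries uniform on $[-\tau/\sqrt d,\tau/\sqrt d]$. We have $\mathbb E\|\Xi\|\le C\tau$. Since $H$ has bounded entries, also $\mathbb E_\Xi\|H\Xi\|_{HS}^2\le C\tau^2nl$. By considering $V_0+\Xi$, we see that
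$$\operatorname{vol}\{V\in\mathcal V_l:\|HV\|_{HS}^2\le C\tau^2nl\}\ge\tfrac12(2\tau/\sqrt d)^{dl}.$$

Integrating (3.5) over $\mathcal V_l$ therefore gives
$$\mathbb E\big[e^{-|Hu|^2/(2n)}\mathbf 1_{\kappa\ge l}\big]\le C^n(C/\tau)^{dl}e^{C\tau^2nl-cnl}\,\Pi(u)\le C^ne^{-cnl/2}\,\Pi(u).$$
For the last inequality, choose $\tau$ small and then $\rho$ small. The final bound also holds for $l=0$. Finally, $\det(1+N^2H^TH/n)^{-1/2}\le\tau^{-d}N^{\kappa-d}$. Summing over the values of $\kappa$ proves (3.4).

**Step 4: the first structured scale.** Suppose that $\mathcal G$ holds and that $(E,J,w)$ satisfies (3.2), with $\gamma\le a$. Put $u=\sqrt n\,w/|w|$. Choose a set $I$ of size $d$ that contains $d/2$ spread coordinates of $w/|w|$ and also a set $I'\subset J$ of size $d/2$.

Let $\mathcal D$ be the family of functions on $\mathbb R^I$ consisting of $\Delta_{H_i}$, for $i\notin I$, and $v\mapsto\Delta_X(v_{I'})$. By (2.1), there is a constant $a_0\in(0,1)$ such that
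$$\Delta_{H_i}(su_I)\ge a_0s^2n\qquad(|s|\le a_0,\ i\notin I).$$
Let $s_0$ be the least $s\ge a_0$ such that $\Delta(su_I)\le\gamma^2n$ for some $\Delta\in\mathcal D$. By (3.2), $s_0$ exists and is at most $|w|/\sqrt n$.

Put $x^0=s_0u/\gamma$, and let $N$ be the power of two with $N\le s_0/\gamma<2N$. Then
$$a_0/(2\gamma)\le N\le e^{\gamma^3n},\qquad\operatorname{dist}((B_0-E)x^0,U)\le n.$$
Every $x$ in the unit cube $x^0+[0,1]^n$ has the following properties.

- (a) $|x|\le3N\sqrt n$.
- (b) $\Delta(\gamma x_I)\le C\gamma^2n$ for some $\Delta\in\mathcal D$.
- (c) $\Pi(x_I)\le(C/N)^{n-d}$.

Property (a) is clear, and (b) follows from (2.1). For (c), the minimality of $s_0$ gives
$$\Delta_{H_i}(tx_I^0)\ge n\min(a_0t^2N^2,\gamma^2)\qquad(|t|<\gamma).$$
When $\gamma$ is small, $N$ is large. Hence for $|t|\le c\gamma$,
$$\Delta_{H_i}(tx_I)\ge\tfrac12\Delta_{H_i}(tx_I^0)-Ct^2n\ge\tfrac n4\min(a_0t^2N^2,\gamma^2).$$
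It follows that $\mathbb E\psi_{H_i}(gx_I/\sqrt n)\le C/N+3e^{-c\gamma^2n}\le C/N$, because $N\le e^{\gamma^3n}$. This proves (c).

Choose $E'$ from a fixed $(\sqrt n/N)$-net of $[-L\sqrt n,L\sqrt n]$. Choose $z$ from a fixed $n$-net of the ball of radius $CNn$ in $U$. For a suitable choice among these $O(N^3)$ pairs, the whole cube satisfies
$$|(B_0-E')x-z|\le Cn.\tag{3.6}$$

**Step 5: the expected volume.** Fix $I,I',N,E',z$. Let $\Omega$ be the deterministic set of all $x$ satisfying (a)–(c), and let $\Omega_I$ be its projection to $\mathbb R^I$. By (a) and (b),
$$\operatorname{vol}\Omega_I\le C^n\sum_{\Delta\in\mathcal D}\int_{\mathbb R^I}e^{-|v|^2/(2N^2)-\Delta(\gamma v)/\gamma^2}\,dv\le C^nN^d\gamma^{d/2}.$$
Indeed, each $\Delta\in\mathcal D$ involves at least $d/2$ coordinates. Each of these contributes at most $C\gamma N$, by (2.3) with $R=\gamma N\ge c$. Every other coordinate contributes $CN$.

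By (3.3) and (a), the expected volume of the set of $x\in\Omega$ satisfying (3.6) is at most
$$C^n\int_{\Omega_I}\mathbb E\Big[e^{-|Hv|^2/(2n)}\int_{\mathbb R^{I^c}}e^{-|H^Tx'|^2/(2n)-|x'|^2/(2N^2)}\,dx'\Big]dv.$$
The inner integral equals $(2\pi N^2)^{(n-d)/2}\det(1+N^2H^TH/n)^{-1/2}$. By (3.4) and (c), the expected volume is at most
$$C^nN^{n-d}N^{-d}N^{-(n-d)}\operatorname{vol}\Omega_I\le C^n\gamma^{d/2}.$$

On $\mathcal G$, a solution of (3.2) forces one of these volumes to be at least $1$, by Step 4. There are at most $C^n$ choices of $(I,I',N,E',z)$. Markov's inequality bounds the total probability by $C^n\gamma^{d/2}$. This is at most $e^{-n}$ when $\gamma$ is small. ∎

## 4. A joint linear and quadratic small ball estimate

Fix an admissible $X\in\mathbb R^n$ and constants $c_0\in(0,1)$ and $C_0\ge1$. Split $[n]$ into two halves $J_1,J_2$, each of size at least $n/3$. Put $Y_s=(X-X')_{J_s}$ for $s=1,2$.

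A deterministic symmetric matrix $D$ is *$y$-good* if
$$\Delta(w_J)+n^{-2}\operatorname{dist}(Dw,\mathbb Ry)^2\ge c_0\min(|w|^2,n)\qquad(|J|\ge n/3,\ |w|\le e^{c_0n}).\tag{4.1}$$
It is *regular* if both of the following hold:

- $\mathbb P(D\text{ is not }Y_s\text{-good})\le e^{-c_0n}$ for $s=1,2$.
- At most one eigenvalue of $D$ has modulus greater than $C_0n$.

A regular matrix is $y$-good for some $y$, and hence is $0$-good.

**Proposition 4.1.** There is $c_1>0$ such that the following holds. Let $D$ be regular and $e^{-c_1n}\le\varepsilon\le1$. Let $Z=X+m$, where $m$ is deterministic and $|m|\le C_0\sqrt n$. Let $P$ be the orthogonal projection onto the span of $r$ orthonormal eigenvectors of $D$, where $0\le r\le2\sqrt n$. Assume that $\|DP\|\le4\varepsilon\sqrt n$. Write $\mathcal L$ for the event $|PZ|\le C_0\varepsilon\sqrt{r+1}$.

(a) We have $\mathbb P(\mathcal L)\le C^{r+1}\varepsilon^r+e^{-cn}$.

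(b) Suppose also that the eigenvalues of $D$ on $\ker P$ have modulus at least $\varepsilon$. Let $Q$ equal $D^{-1}$ on $\ker P$ and $0$ on the range of $P$. Then for every real $b$,
$$\mathbb P\Big(\mathcal L,\ \ \frac1{C_0(r+1)}\le|QZ|^2\le C_0,\ \ |Z^TQZ-b|\le C_0\varepsilon\Big)\le(C\varepsilon)^{r+1}+e^{-cn}.$$

*Proof.* We take $c_1\le c_0/2$ throughout. Since $r\le2\sqrt n$, factors $C^{r+1}$ can be absorbed into terms $e^{-cn}$.

If $D$ is $y$-good, $|J|\ge n/3$, $|w|\le e^{c_0n}$ and $\operatorname{dist}(Dw,\mathbb Ry)\le Cn$, then (4.1) gives
$$\psi(w_J)\le Ce^{-c_0|w|^2/4}+e^{-cn}.\tag{4.2}$$
We have $|g|\le2\sqrt n$ except with probability $e^{-cn}$. In that case (4.2) applies to $w=Pg/\varepsilon$ with $y=0$. Therefore
$$\mathbb Ee^{-|PZ|^2/(2\varepsilon^2)}\le\mathbb E\psi(Pg/\varepsilon)\le C^{r+1}\varepsilon^r+e^{-cn},\tag{4.3}$$
and (a) follows.

For (b), put
$$T=\max(1,\|Q\|),\qquad\omega=\varepsilon^r/T.$$
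For $\alpha\in[1,2]$ and $|t|\le1/\varepsilon$, define
$$\Psi(\alpha,t)=\mathbb E\exp\Big(-\frac{|PZ|^2}{2\varepsilon^2}-\frac\alpha2|QZ|^2+\mathrm itZ^TQZ\Big).$$
Let $p$ be a constant integer, chosen below. Set $\chi(s)=e^{-s/2}(1-e^{-s/(2p)})^p$ and
$$\Phi(t)=\mathbb E\Big[e^{-|PZ|^2/(2\varepsilon^2)}\chi(|QZ|^2)e^{\mathrm itZ^TQZ}\Big]=\sum_{l=0}^p(-1)^l\binom pl\Psi(1+l/p,t).$$
We will prove that
$$|\Phi(t)|\le C^{r+1}\omega\,(1+|t|/T)^{-2}+e^{-cn}\qquad(|t|\le1/\varepsilon).\tag{4.4}$$

This implies (b). On the event in (b), the weight $e^{-|PZ|^2/(2\varepsilon^2)}\chi(|QZ|^2)$ is at least $C^{-(r+1)}$. Majorise the indicator of $[-C_0,C_0]$ by a nonnegative Schwartz function whose Fourier transform is supported in $[-1,1]$. The probability in (b) is then at most
$$C^{r+1}\varepsilon\int_{|t|\le1/\varepsilon}|\Phi(t)|\,dt\le C^{r+1}\varepsilon\omega T+e^{-cn},$$
as required.

To prove (4.4), fix $t$. Define $R=\min(1,t^2Q^2)$ by functional calculus, and put
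$$\nu=\operatorname{tr}R,\qquad\sigma=|t|/T.$$

**Step 1: decoupling.** We show that, for a constant $c_2>0$ independent of $c_1$ and $p$,
$$|\Psi(\alpha,t)|\le C^{r+1}\omega e^{-c_2\nu}+e^{-cn}\qquad(1\le\alpha\le2).\tag{4.5}$$
After exchanging the halves if necessary, $\sum_{j\in J_1}R_{jj}\ge\nu/2$. Put $Y=Y_1$, $V=Z-Y/2$ and $\Lambda=P/\varepsilon+\sqrt\alpha\,Q$. Then
$$\|\Lambda\|\le2/\varepsilon,\qquad\|D\Lambda\|\le4\sqrt n,\qquad\det(1+c\Lambda^2)^{-1/2}\le C^{r+1}\omega.$$

Apply Cauchy–Schwarz in $X_{J_2}$, which duplicates the variables in $J_1$. The two resulting copies of $Z$ are $V\pm Y/2$. Thus
$$|\Psi|^2\le\mathbb E\exp\big(-|\Lambda V|^2-\tfrac14|\Lambda Y|^2+2\mathrm it\langle QY,V\rangle\big).$$
Write $e^{-|\Lambda V|^2}=\mathbb E_ge^{\mathrm i\sqrt2\langle\Lambda g,V\rangle}$ and integrate over $X_{J_2}$. This gives
$$|\Psi|^2\le\mathbb E\big[e^{-|\Lambda Y|^2/4}\psi(w_{J_2})\big],\qquad w=2tQY+\sqrt2\Lambda g.$$

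At an additive cost of $e^{-cn}$, we may assume that $D$ is $Y$-good, $|g|\le2\sqrt n$ and $|\Lambda Y|\le\sqrt n$. Then $|PY|\le\varepsilon\sqrt n$ and $|QY|\le\sqrt n$. So $|w|\le C\sqrt n/\varepsilon$ and
$$|Dw-2tY|=|-2tPY+\sqrt2D\Lambda g|\le Cn.$$
We may therefore apply (4.2) and then drop the restrictions. Gaussian integration gives
$$\mathbb E_ge^{-c_0|w|^2/4}=\det(1+c_0\Lambda^2)^{-1/2}\exp\big(-c_0t^2\,Y^TQ^2(1+c_0\Lambda^2)^{-1}Y\big).$$

For a small constant $\beta$, we have the matrix inequality
$$\Lambda^2/8+c_0t^2Q^2(1+c_0\Lambda^2)^{-1}\ge\beta R.$$
It is trivial on the range of $P$. On an eigenvector of $Q$ with eigenvalue $q\neq0$, use the first term if $|q|\ge1$ and the second if $|q|<1$. Hence
$$|\Psi|^2\le C^{r+1}\omega\,\mathbb Ee^{-|\Lambda Y|^2/8-\beta Y^TRY}+e^{-cn}.$$

The vector $Y$ is admissible in $\mathbb R^{J_1}$, and $\Delta_Y\ge\Delta_X$ there. Write $e^{-|\Lambda Y|^2/8}=\mathbb E_ge^{\mathrm i\langle\Lambda g/2,Y\rangle}$. By (2.5), and then (4.2) with $y=0$,
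$$\mathbb Ee^{-|\Lambda Y|^2/8-\beta Y^TRY}\le Ce^{-c\nu}\,\mathbb E\psi\big((\Lambda g/2)_{J_1}\big)\le C^{r+1}\omega e^{-c\nu}+e^{-cn}.$$
Taking square roots proves (4.5).

**Step 2: the remaining frequencies.** Let $\sigma_0$ be a large constant. If $\sigma\le\sigma_0$ or $c_2\nu\ge2\log\sigma$, then (4.5) implies (4.4). So assume that
$$|t|\ge\sigma>\sigma_0,\qquad\nu<(2/c_2)\log\sigma.\tag{4.6}$$
By regularity, $Q$ has at least $n/2$ eigenvalues of modulus at least $1/(C_0n)$. Thus
$$\nu\ge\tfrac n2\min\big(1,\ t^2/(C_0n)^2\big).$$
Take $c_1<c_2/4$. Since $\log\sigma\le c_1n$, (4.6) forces $|t|\le C_0n$. Consequently
$$\nu\le C\log n,\qquad t^2\le Cn\nu\le Cn\log n.\tag{4.7}$$

Put $\theta_1=\min(\theta/2,1/(2C_0))$. Let $\mathcal H_1$ be spanned by the eigenvectors of $Q$ whose eigenvalues satisfy $|tq_j|\ge\theta_1$. Put $\mathcal H=\operatorname{ran}P\oplus\mathcal H_1$. Let $Q_2$ equal $Q$ on $\mathcal H^\perp$ and $0$ on $\mathcal H$. Then
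$$\dim\mathcal H_1\le C\nu,\qquad\|tQ_2\|\le\theta_1,\qquad\|tQ_2\|_{HS}^2\le\nu,\qquad\|D|_{\mathcal H}\|\le C\sqrt{n\log n}.\tag{4.8}$$

From now on we allow complex $\alpha$ with $|\alpha|\le\sigma$. Such $\alpha$ satisfy $|\alpha|\le|t|$ and $|\alpha|\|Q\|\le|t|$. For $w\in\mathcal H$ put
$$M_\alpha=\mathrm itQ_2-\frac\alpha2Q_2^2,\qquad\Theta_\alpha(w)=\mathbb Ee^{\mathrm i\langle w,Z\rangle+Z^TM_\alpha Z},\qquad w_2=2tQ_2m.$$
By (4.8), $\|M_\alpha\|\le\theta$, and both $\|M_\alpha\|_{HS}^2$ and $\operatorname{Re}\mathbb EX^TM_\alpha X$ are at most $C\nu$. Expanding $Z=X+m$ and applying (2.4) gives
$$|\Theta_\alpha(w)|\le C\psi(w+w_2)\exp\Big(C\nu+C|\alpha|^2|Q_2^2m|^2-\tfrac12\operatorname{Re}\alpha\,|Q_2m|^2\Big).$$
The last two terms in the exponent sum to at most $C|w_2|^2/|t|$. For $\alpha\in[1,2]$ their sum is nonpositive, because $\|Q_2\|\le1/\sigma_0$. Thus
$$|\Theta_\alpha(w)|\le Ce^{C\nu}\psi(w+w_2)\qquad(1\le\alpha\le2).\tag{4.9}$$

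Next, $w_2\perp w$, $|w_2|\le\sqrt n$ and $|Dw_2|^2/n^2\le Ct^2/n\le C\nu$. Apply (4.1) to $w+w_2$ with $y=0$, using
$$\min(|w+w_2|^2,n)\ge\tfrac12\min(|w|^2,n)+\tfrac12|w_2|^2.$$
For large $\sigma_0$, the resulting decay in $|w_2|^2$ absorbs the term $C|w_2|^2/|t|$. So for $|\alpha|\le\sigma$ and $|w|\le e^{c_0n}/2$,
$$|\Theta_\alpha(w)|\le C\exp\big(C\nu-c\min(|w|^2,n)+|Dw|^2/n^2\big).\tag{4.10}$$

Use coordinates $w_j$ in an orthonormal basis of $\mathcal H$ that diagonalises $P$ and $Q$. Put $a_j=\varepsilon^{-2}$ on the range of $P$, and $a_j=\alpha q_j^2-2\mathrm itq_j$ on $\mathcal H_1$. For $\alpha\in[1,2]$, Gaussian Fourier inversion gives
$$\Psi(\alpha,t)=\int_{\mathcal H}\mathcal K_\alpha(w)\Theta_\alpha(w)\,dw,\qquad\mathcal K_\alpha(w)=\prod_j(2\pi a_j)^{-1/2}e^{-w_j^2/(2a_j)}.$$
If $\mathcal H=\{0\}$, the integral means evaluation at $0$. Write $\Psi=\Psi_0+\Psi_1$, where $\Psi_0$ is the integral over $|w|\le\sqrt n$.

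**Step 3: analytic continuation of $\Psi_0$.** For $|\alpha|\le\sigma$, the coefficients on $\mathcal H_1$ satisfy
$$|\operatorname{Im}a_j|\ge|tq_j|\ge\theta_1,\qquad|\operatorname{Re}(1/a_j)|\le|\alpha|/t^2\le1/|t|.$$
Hence $\Psi_0$ extends analytically to the disc $|\alpha|<\sigma$. If $T>1$, one of these coefficients has modulus at least $|t|T\ge T^2$. In all cases,
$$|\mathcal K_\alpha(w)|\le e^{C\nu}\omega\,e^{|w|^2/(2|t|)}.$$

By (4.8), $|Dw|^2/n^2=o(1)|w|^2$ on $\mathcal H$. For large $\sigma_0$, (4.10) and (4.6) therefore give, throughout the disc,
$$|\Psi_0(\alpha,t)|\le Ce^{C\nu}\omega\int_{\mathcal H}e^{-c|w|^2}dw\le C^{r+1}e^{C\nu}\omega\le C^{r+1}\omega\,\sigma^{C_3}.$$
The constant $C_3$ does not depend on $p$. Choose $p=\lceil C_3\rceil+2$.

Cauchy's estimate on circles of radius $\sigma/2$ gives $|\partial_\alpha^p\Psi_0|\le C^{r+1}\omega\sigma^{-2}$ on $[1,2]$. The sum defining $\Phi$ is a $p$-th finite difference in $\alpha$. So $\Psi_0$ contributes at most $C^{r+1}\omega\sigma^{-2}$ to $|\Phi(t)|$.

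**Step 4: the term $\Psi_1$.** Here we only need $\alpha\in[1,2]$. By (4.7) and (4.8), the measure $|\mathcal K_\alpha(w)|\,dw$ has total mass
$$\prod_j\big(|a_j|/\operatorname{Re}a_j\big)^{1/2}\le(Ct^2)^{\dim\mathcal H_1}\le e^{C\log^2n}.$$
After normalisation, it is the law of $w=Pg/\varepsilon+\Gamma g_1$. Here $g_1$ is an independent standard Gaussian vector in $\mathcal H_1$, and $\Gamma=(\alpha Q^2+4t^2/\alpha)^{1/2}$ on $\mathcal H_1$. Note that $\|\Gamma\|\le C|t|$ and $\|D\Gamma\|\le Ct^2\le Cn\log n$.

We bound $\mathbb E[|\Theta_\alpha(w)|\mathbf 1_{|w|>\sqrt n}]$ in three cases.

- Suppose $|g|\le2\sqrt n$ and $|g_1|\le n^{1/3}$. Then $|w|\le e^{c_0n}/2$ and $|Dw|^2/n^2=o(n)$. So (4.10) bounds the integrand by $e^{-cn}$.
- The event $|g|>2\sqrt n$ contributes at most $e^{-cn}$, because $|\Theta_\alpha|\le1$.
- The event $|g_1|>n^{1/3}$ has probability at most $e^{-\sqrt n}$. For each fixed $g_1$, (4.9), (2.2) and (4.3) give $\mathbb E_g|\Theta_\alpha(w)|\le n^C(C^{r+1}\varepsilon^r+e^{-cn})$.

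It follows that
$$|\Psi_1(\alpha,t)|\le C^{r+1}\varepsilon^re^{-\sqrt n/2}+e^{-cn}\le C^{r+1}\omega\sigma^{-2}+e^{-cn},$$
where we used $T\sigma^2\le t^2\le Cn\log n$. Together with Step 3, this proves (4.4). ∎

## 5. Removing one row and column

**Proposition 5.1.** Let $A\in\mathcal M_{n+1}(K)$, and let $B_l$ be obtained by deleting its $l$-th row and column. Let $L$ be a constant, $1\le j\le2\sqrt n$, $0\le\varepsilon\le1$ and $\eta=\varepsilon j/\sqrt n$. For each $l$, let $E_l$ be a real random variable and $\mathcal E_l$ an event, both determined by $B_l$. Let $\mathcal E$ be an event on which

- every $\mathcal E_l$ holds and every $|E_l|\le L\sqrt n$;
- $A$ has at least $j$ eigenvalues in $\bigcap_l[E_l-\eta,E_l+\eta]$.

Then
$$\mathbb P(\mathcal E)\le(C\varepsilon)^j\max_l\mathbb P(\mathcal E_l)+e^{-cn}.$$

*Proof.* The hypotheses persist when $\varepsilon$ is increased, so we may assume that $\varepsilon\ge e^{-c_1n}$.

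**Balanced indices.** On $\mathcal E$, let $\mathcal V$ be the span of $j$ orthonormal eigenvectors whose eigenvalues lie in the stated interval. Let $\pi_l$ be the squared norm of the projection of the coordinate vector $e_l$ onto $\mathcal V$. Then $\sum_l\pi_l=j$.

Apply Proposition 3.1 to $A$, with $y=0$ and any admissible $X$. Recall that $\eta\le2$ and $\Delta(w_J)\le C|w_J|^2$. Outside an event of probability $e^{-cn}$, every unit $w\in\mathcal V$ therefore satisfies $|w_J|^2\ge c$ for all $|J|\ge(n+1)/3$. Summing over an orthonormal basis of $\mathcal V$ gives $\sum_{l\in J}\pi_l\ge cj$ for all such $J$.

For a suitable $c$, fewer than a third of the indices thus have $\pi_l<cj/n$. Fewer than a third have $\pi_l>3j/n$. So at least a third of the indices are *balanced*, meaning that
$$cj/n\le\pi_l\le3j/n.$$

**Conditions on the deleted column.** Fix a balanced index $l$ and move it to the last position. Write $E=E_l$, $\pi=\pi_l$ and
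$$A=\begin{pmatrix}B&Z\\Z^T&a\end{pmatrix}.$$
Every unit vector $u=(u',u_*)\in\mathcal V$ satisfies
$$(B-E)u'+u_*Z=y',\qquad Z^Tu'+(a-E)u_*=y_*,\tag{5.1}$$
where $y=(y',y_*)$ has norm at most $\eta$.

First let $u$ be the normalised projection of $e_l$ onto $\mathcal V$, so that $u_*=\sqrt\pi$. Apply $S=((B-E)^2+\eta^2)^{-1/2}$ to the first equation. This gives
$$|SZ|^2\le4/\pi\le Cn/j.\tag{5.2}$$

By interlacing, $B$ has at least $j-1$ eigenvalues within $2\eta$ of $E$. Put $r=j$ if it has at least $j$ such eigenvalues, and $r=j-1$ otherwise. Let $P$ project onto $r$ corresponding orthonormal eigenvectors, chosen as a function of $B$. By (5.2),
$$|PZ|^2\le5\eta^2|SZ|^2\le C\varepsilon^2j.\tag{5.3}$$

Suppose now that $r=j-1$. Let $G$ equal $(B-E)^{-1}$ on $\ker P$ and $0$ on the range of $P$. Then
$$\|G\|\le1/(2\eta),\qquad|GZ|^2\le\tfrac54|SZ|^2\le Cn/j.$$
Since $\dim\mathcal V>r$, there is a unit vector $u\in\mathcal V$ with $Pu'=0$. Put $\zeta=(-GZ,1)$. For this $u$, the equations (5.1) give
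$$u=u_*\zeta+(Gy',0),\qquad u_*(a-E-Z^TGZ)=\langle\zeta,y\rangle.$$

The first identity implies $|u_*||\zeta|\ge1/2$. Since $u_*^2\le\pi\le3j/n$, we get $1+|GZ|^2\ge n/(12j)$. As $j\le2\sqrt n$, it follows that $|GZ|^2\ge cn/j$. The second identity then gives
$$|a-E-Z^TGZ|\le2\eta|\zeta|^2\le C\varepsilon\sqrt n.$$
With $Q=G/\sqrt n$ and $b=(a-E)/\sqrt n$, we have shown that
$$c/j\le|QZ|^2\le C/j,\qquad|Z^TQZ-b|\le C\varepsilon.\tag{5.4}$$

**The probability of these conditions.** For each $l$, let $\mathcal F_l$ be the event that all of the following hold:

- $\mathcal E_l$ holds and $|E_l|\le L\sqrt n$;
- $B_l$ has at least $j-1$ eigenvalues within $2\eta$ of $E_l$;
- (5.3) holds, and (5.4) holds if $r=j-1$.

Counting balanced indices gives
$$\mathbb P(\mathcal E)\le\frac3{n+1}\sum_l\mathbb P(\mathcal F_l)+e^{-cn}.$$

Fix $l$. The column has the form $Z=X+m$. Here $X$ is admissible and independent of $(B,a)$, and $m$ is deterministic with $|m|\le C\sqrt n$.

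Apply Proposition 3.1 to $B$, with $y$ equal to each value of $Y_1$ or $Y_2$. Then use Fubini's theorem and Markov's inequality. Also use $\|W\|\le C\sqrt n$ and the fact that $\mathbf 1\mathbf 1^T$ has rank one. For suitable $c_0$ and $C_0$, with probability at least $1-e^{-cn}$ over $B$, the matrix $D=\sqrt n(B-E)$ is regular simultaneously for all $|E|\le L\sqrt n$.

Condition on such a $B$ and on $a$. We have $\|DP\|\le2\varepsilon j\le4\varepsilon\sqrt n$. If $r=j$, apply Proposition 4.1(a). If $r=j-1$, the other eigenvalues of $D$ have modulus greater than $2\varepsilon j$, so Proposition 4.1(b) applies. In either case the conditional probability of $\mathcal F_l$ is at most $(C\varepsilon)^j\mathbf 1_{\mathcal E_l}+e^{-cn}$. Averaging completes the proof. ∎

## 6. Proofs of the main results

**Theorem 1.1 for $k\le\sqrt n$.** Put $\eta=\varepsilon k/\sqrt n$. For $1\le j\le k+1$, let $p_j$ be the maximum of
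$$\mathbb P\big(\lambda_{i+j-1}(A')-\lambda_i(A')\le\eta\big)$$
over the principal submatrices $A'$ of $A$ of order $n-(k+1-j)$. These submatrices belong to our class with parameter $2K$. We have $p_1=1$, and we must bound $p_{k+1}$. We claim that
$$p_j\le(C\varepsilon k/j)^j\,p_{j-1}+e^{-cn}\qquad(2\le j\le k+1).\tag{6.1}$$

Let $B_l$ be the minors of $A'$, and put
$$E_l=\lambda_i(B_l),\qquad\mathcal E_l=\{\lambda_{i+j-2}(B_l)-\lambda_i(B_l)\le\eta\}.$$
Suppose $\lambda_{i+j-1}(A')-\lambda_i(A')\le\eta$. By interlacing, every $\mathcal E_l$ holds, and these $j$ eigenvalues of $A'$ lie within $\eta$ of every $E_l$. In particular $p_j\le p_{j-1}$. This proves (6.1) when $\varepsilon k/j\ge1$.

Otherwise $\eta\le2$. Outside an event of probability $e^{-cn}$, at most one eigenvalue of $A'$ has modulus greater than $C\sqrt n$. Since $j\ge2$, this gives $|E_l|\le C\sqrt n$ for all $l$. Proposition 5.1 now proves (6.1).

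Since $(k/j)^j\le e^{k-j}$, every $1\le h\le k+1$ satisfies
$$\prod_{j=h}^{k+1}(C\varepsilon k/j)^j\le(Ce\varepsilon)^{\sum_{j=h}^{k+1}j}.$$
We may assume $Ce\varepsilon\le1$, as otherwise the theorem is trivial. All these products are then at most $1$. Iterating (6.1), and using $\sum_{j=2}^{k+1}j=k(k+3)/2$, gives
$$p_{k+1}\le(Ce\varepsilon)^{k(k+3)/2}+ke^{-cn}.$$
This is the required bound.

**Theorem 1.2 for $k\le\sqrt n$.** Keep $\eta=\varepsilon k/\sqrt n$. Let $p_j$ now be the largest probability that a given principal submatrix of order $n-k+j$ has at least $j$ eigenvalues within $\eta$ of $E$. Then $p_0=1$. Interlacing and Proposition 5.1 with $E_l=E$ give (6.1) for $1\le j\le k$. The same iteration gives the exponent $\sum_{j=1}^kj=k(k+1)/2$.

**Both theorems for $k>\sqrt n$.** Put $k_0=\lfloor\sqrt n\rfloor$. Apply Theorem 1.1 with $k_0$ and a small constant $\varepsilon$, and take a union bound over $i$. With probability at least $1-e^{-cn}$,
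$$\lambda_{i+k_0}-\lambda_i\ge ck_0/\sqrt n\quad\text{for all }i.$$
Summing over consecutive blocks gives $\lambda_{i+h}-\lambda_i\ge ch/(2\sqrt n)$ for all $h\ge k_0$ and all $i\le n-h$. Taking $h=k$ or $h=k-1$ proves both theorems when $\varepsilon$ is below a small constant. For larger $\varepsilon$ they are trivial once $C$ is large. ∎

**Proof of Proposition 1.4.** The ordered GOE eigenvalues have density proportional to
$$\prod_{a<b}(\lambda_b-\lambda_a)\prod_ae^{-\lambda_a^2/4}.$$
Condition on all eigenvalues other than $\lambda_i,\dots,\lambda_{i+k}$. These $k+1$ points range over an interval. Their density is proportional to their Vandermonde determinant times $\exp(-\sum_aV(\lambda_a))$, where $V$ is convex on that interval.

Contract the points towards their mean by a factor $s\in(0,1]$. This map is injective and has Jacobian $s^k$. It multiplies the Vandermonde determinant by $s^{k(k+1)/2}$. By convexity, it does not increase $\sum_aV(\lambda_a)$. Hence, for every $x>0$,
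$$\mathbb P(\lambda_{i+k}-\lambda_i\le sx)\ge s^{k(k+3)/2}\,\mathbb P(\lambda_{i+k}-\lambda_i\le x).\tag{6.2}$$

Moreover,
$$\frac1{n-k}\sum_{i=1}^{n-k}(\lambda_{i+k}-\lambda_i)\le\frac{\min(k,n-k)}{n-k}(\lambda_n-\lambda_1)\le\frac{4k}n\|A\|.$$
Take expectations and apply Markov's inequality twice. At least half of the indices $i$ then satisfy $\mathbb P(\lambda_{i+k}-\lambda_i\le Ck/\sqrt n)\ge1/2$. For these indices, apply (6.2) with $x=Ck/\sqrt n$ and $s=\varepsilon/C$. ∎
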